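\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}

\newcommand{\dx}{\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}

\title{Convergence of the random vortex method\\ with creation of vorticity at a no-slip wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the convergence of Chorin's random vortex method for the two-dimensional Navier--Stokes equations with the no-slip condition, in any smooth bounded domain. At each time step, vortices of circulation $\pm1/N$ are created on the wall to cancel the slip computed from the particles. All vortices then make a Gaussian step, are convected, and are discarded if they have left the fluid. Adapting an idea of Jourdain and Roux for scalar conservation laws, we also kill close couples of particles with opposite signs, by a rule which introduces no bias. The killing bounds the population in terms of the computed vorticity, and this closes the estimate on the noise. For smooth data and a time step $h$ of order $(\log N)^6/N$, with overwhelming probability the number of particles remains $O(N)$ and the $L^2$ error on the velocity is $O(N^{-1/2}(\log N)^3)$, uniformly on bounded time intervals. We also prove convergence for finite energy data whose vorticity is a measure, and, when $N\geq h^{-4}$, for the scheme without killing.
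\end{abstract}

\section*{Introduction}

This paper deals with the approximation by stochastic particles of the Navier--Stokes equations
\begin{equation}\label{eq:NS}
\partial_tu+u\cdot\nabla u+\nabla p=\Delta u,\qquad\dive u=0,\qquad u|_{\partial\Omega}=0,\qquad u(0)=u_0,
\end{equation}
in a bounded connected open set $\Omega\subset\R^2$ with smooth boundary. The viscosity has been set to $1$ by rescaling time and velocity.

The vorticity $\omega=\curl u$ solves $\partial_t\omega+u\cdot\nabla\omega=\Delta\omega$, the Fokker--Planck equation of a Brownian particle with drift $u$. This equation comes with no local boundary condition: the wall emits whatever vorticity is needed to keep the fluid from slipping. The random vortex method, introduced by Chorin in 1973 \cite{chorin}, imitates this mechanism. The vorticity is carried by signed particles, and at each time step the slip which they induce on the wall is computed and turned into new particles.

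Without a wall, the method is well understood. Its convergence was proved by Marchioro and Pulvirenti \cite{MP}, Goodman \cite{goodman} and Long \cite{long}, and the mean-field limit holds even for unregularized vortices \cite{FHM,JW}. With a wall, the known results are partial. The algorithm was recast as a deterministic product formula in \cite{CHMM}, and Benfatto and Pulvirenti \cite{BP} proved the convergence of that formula in the half-plane. Beale and Greengard \cite{BG} treat bounded domains, for a deterministic splitting in which a Stokes solver enforces the boundary condition. For particles, Hald \cite{hald} handles creation in a one-dimensional model problem. Jourdain and M\'el\'eard \cite{JM} and Grotto, Luongo and Maurelli \cite{GLM} prove convergence in bounded domains when the flux of vorticity through the wall is \emph{prescribed}. To our knowledge, convergence to \eqref{eq:NS} has remained open when the created vorticity is computed from the particles themselves, as the no-slip condition demands. We prove it here, with a rate.

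The difficulty is a feedback loop. The noise depends on the number of particles, the slip depends on the noise, and the number of created particles depends on the slip. The obvious estimate lets the population grow by a constant factor at every step. We break the loop with the idea of Jourdain and Roux \cite{JR}, which goes back in continuous time to \cite{jourdain}. They represent the derivative of the solution of a scalar conservation law by signed particles and, at each step of an Euler scheme, kill close couples with opposite signs. The particles then inherit the decay of the total variation of the solution. In our setting the derivative is the vorticity. Killing makes the population comparable to the $L^1$ norm of the smoothed vorticity, and an energy estimate controls this norm.

We have to kill at distances comparable to the diffusive step, where plain deletion would create a bias. We therefore give the two particles of a couple mirror-image steps \cite{LR} and kill them only if they land at the same point. This kind of unbiased cancellation is used in fermion Monte Carlo \cite{LZK}. The other ingredient is that, on average, creating, diffusing and discarding vortices amounts to alternating the heat semigroup of the plane with an orthogonal projection. Convergence without a rate of this linear product formula follows from Kato's theorem \cite{kato}. To get a rate we borrow the elliptic projection and the duality argument of finite element theory \cite{thomee}.

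Section~\ref{sect:scheme} describes the particle system and Section~\ref{sect:sol} recalls what we need about \eqref{eq:NS}. Section~\ref{sect:results} contains the three convergence theorems and their proofs.

We fix a horizon $T>0$. Constants written $C$ or $c$ depend only on $\Omega$, $T$ and $\|u_0\|_{L^2}$. Constants written $K$ may also depend on the solutions of \eqref{eq:NS} under consideration. None depends on the discretization parameters.

\section{The vortex approximation}\label{sect:scheme}

Let $O_0,\dots,O_J$ be the connected components of $\R^2\setminus\Omega$, the unbounded one being $O_0$. Velocity fields given in $\Omega$ are extended by zero. We set $\nabla^\perp=(\partial_2,-\partial_1)$ and $\curl v=\partial_1v_2-\partial_2v_1$. We denote by $\mathcal L$ the space of Lipschitz functions on $\R^2$ which vanish on $O_0$ and are constant on each $O_j$. For a finite signed measure $\mu$, the number $|\mu|$ is its total variation norm, and $\scal\mu\psi=\int\psi\,\dx\mu$.

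We first recall how velocity is recovered from vorticity. For $1\leq j\leq J$, let $\chi_j\in\mathcal L$ be harmonic in $\Omega$, equal to $1$ on $O_j$ and to $0$ on the other components. Let $G$ be the Green operator of $-\Delta$ in $\Omega$ with Dirichlet condition, and $\mathfrak p$ the Poisson kernel. Given a finite signed measure $\mu$ on $\R^2$, set
$$v[\mu]=\nabla^\perp\Big(G(\one_\Omega\mu)+\sum_{j=1}^Jc_j\chi_j\Big),\qquad\text{where }\ \sum_{k=1}^Jc_k\int\nabla\chi_j\cdot\nabla\chi_k=\scal\mu{\chi_j}.$$
This field is integrable, divergence free in $\R^2$, and zero outside $\Omega$. Its curl in $\R^2$ is
\begin{equation}\label{eq:Pi}
\Pi\mu=\one_\Omega\mu+s[\mu],\qquad s[\mu]=\Big(-\int_\Omega\mathfrak p(x,\cdot)\mu(\dx x)+\sum_{j=1}^Jc_j\partial_n\chi_j\Big)\dx S,
\end{equation}
where $\dx S$ is the length measure on $\partial\Omega$ and $n$ the outer normal. Thus $s[\mu]$ is the vortex sheet which cancels the slip of $v[\mu]$. The field $v[\mu]$ depends only on $\one_\Omega\mu$ and on the numbers $\mu(O_j)$, $j\geq1$, and \eqref{eq:Pi} shows that $\Pi$ preserves these data. Hence, for some $C_\Omega\geq1$,
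$$\Pi^2=\Pi,\qquad\scal{\Pi\mu}\psi=\scal\mu\psi\ \text{ for }\psi\in\mathcal L,\qquad|\Pi\mu|\leq C_\Omega|\mu|.$$

The scheme has three parameters: the time step $h$, the inverse $N\geq1$ of the circulation of a particle, and the killing distance $\eps$. To \emph{sample} a measure $\mu$ means to perform $\lceil N|\mu|\rceil$ independent trials. Each trial produces a particle with probability $N|\mu|/\lceil N|\mu|\rceil$. Its position $X_i$ has a law proportional to the variation of $\mu$, and its sign $\gamma_i$ is that of $\mu$ at this point. The resulting measure $\frac1N\sum\gamma_i\delta_{X_i}$ has mean $\mu$.

The state at time $nh$ consists of finitely many signed particles in $\Omega$ and of the circulations $\Gamma^n_1,\dots,\Gamma_J^n$ held by the obstacles. Choosing points $o_j\in O_j$, we set
$$\omega^n=\Pi\Big(\frac1N\sum_i\gamma_i\delta_{X_i}+\sum_{j=1}^J\Gamma_j^n\delta_{o_j}\Big),\qquad s^n=s[\omega^n],\qquad w^n=g*v[\omega^n],$$
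where $g(x)=(4\pi h)^{-1}e^{-|x|^2/4h}$. The computed velocity $w^n$ is the usual Biot--Savart field of the particles and the sheet, with Gaussian blobs.

We assume that $\curl u_0$, taken in $\R^2$, is a finite measure. The initial particles are a sample of $\one_\Omega\curl u_0$, and $\Gamma_j^0=(\curl u_0)(O_j)$. A time step goes as follows.
\begin{enumerate}
\item \emph{Creation.} Add to the system a sample $\tilde s^n$ of $s^n$. The particles now form the measure $\tilde\omega^n=\omega^n+\tilde s^n-s^n$.
\item \emph{Pairing.} In each cell of a fixed square grid of mesh $\eps$, form as many disjoint couples of particles with opposite signs as possible, by any rule depending only on the past.
\item \emph{Diffusion and killing.} Single particles and couples move independently. A single particle goes to a point $Y_i$ with density $g(\cdot-X_i)$. For a couple $\{i,j\}$, draw $Y_i$ in the same way. With probability $1\wedge\frac{g(Y_i-X_j)}{g(Y_i-X_i)}$, set $Y_j=Y_i$ and kill both particles. Otherwise let $Y_j$ be the mirror image of $Y_i$ in the perpendicular bisector of $[X_i,X_j]$.
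\item \emph{Convection.} Move each particle to $X_i'=Y_i+hw^n(Y_i)$, and discard it if $X_i'\notin\Omega$. To get $\Gamma_j^{n+1}$, subtract from $\Gamma_j^n$ the circulation created on $\partial O_j$ in step 1 and add the circulation discarded in $O_j$.
\end{enumerate}
Skipping step 2 gives the \emph{scheme without killing}. This is Chorin's algorithm, in the version where vortices entering the solid are discarded. The killing rule has the following properties.
\begin{itemize}
\item Every $Y_i$ has density $g_i=g(\cdot-X_i)$. Indeed, in a couple, $Y_j$ has density $g_i\wedge g_j+(g_j-g_i)^+=g_j$.
\item A couple survives with probability $\int(g_i-g_j)^+\leq|X_i-X_j|/\sqrt{4\pi h}\leq\eps/\sqrt h$.
\item The number of single particles is $N\sum_{\mathsf c}|\tilde\omega^n(\mathsf c)|$, the sum being over the cells $\mathsf c$.
\item Killed particles lie at the same point, so removing them does not change the vorticity.
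\end{itemize}

By the last property, $\omega^{n+1}=\Pi\big(\omega^n+\frac1N\sum_i\gamma_i(\delta_{X_i'}-\delta_{X_i})\big)$, where the sum runs over all particles present after step 1. Let $\kappa_n(x,\cdot)$ be the law of $Y+hw^n(Y)$ when $Y$ has density $g(\cdot-x)$. Then
\begin{equation}\label{eq:step}
\begin{gathered}
\omega^{n+1}=\Pi(\omega^n\kappa_n+\nu_n),\\
\nu_n=(\tilde s^n-s^n)(\kappa_n-I)+\frac1N\sum_i\gamma_i\big(\delta_{X_i'}-\kappa_n(X_i,\cdot)\big).
\end{gathered}
\end{equation}
The measure $\nu_n$ is centered given the past. The measure $\omega^n\kappa_n$ is the image of $g*\omega^n=\curl w^n$ by the map $x\mapsto x+hw^n(x)$.

\section{Notions of solution}\label{sect:sol}

We write $\|\cdot\|$ and $\scal\cdot\cdot$ for the norm and scalar product of $L^2(\R^2)$, and $\|\cdot\|_q$ for the $L^q$ norm. Let $\HH$ be the space of divergence free fields in $L^2(\R^2)^2$. Let $H$ be the subspace of those which vanish outside $\Omega$, and $V=H\cap H^1(\R^2)^2$. The orthogonal projection $P$ from $L^2(\R^2)^2$ onto $H$ is the restriction to $\Omega$ followed by the Leray projection. The Stokes operator is $A=-P\Delta$, with domain $V\cap H^2(\Omega)$.

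The following facts can be found in \cite[Chapters I and III]{temam}. The projection $P$ is bounded on each $H^k(\Omega)$. For $f\in H$, the field $v=A^{-1}f$ solves $-\Delta v+\nabla p=f$ in $\Omega$, with $\|v\|_{H^2(\Omega)}+\|p\|_{H^1(\Omega)}\leq C\|f\|$. For $u_0\in H$, equation \eqref{eq:NS} has a unique \emph{Leray solution}, that is, a solution $u\in C([0,T];H)\cap L^2(0,T;V)$ of
$$\partial_tu+Au+P(u\cdot\nabla u)=0.$$
It satisfies $\|u(t)\|^2+2\int_0^t\|\nabla u\|^2=\|u_0\|^2$. Any other Leray solution $\bar u$ satisfies
\begin{equation}\label{eq:leray}
\sup_{t\leq T}\|u(t)-\bar u(t)\|\leq C\|u_0-\bar u(0)\|.
\end{equation}

We call $u_0$, and the corresponding solution, \emph{regular} if $u_0\in V\cap H^3(\Omega)$. No further compatibility condition is required. Regular data are dense in $H$. A regular solution satisfies
\begin{equation}\label{eq:reg}
\sup_{t\leq T}\|Au(t)\|+\int_0^T\big(\|A\partial_tu\|+\|\partial_t^2u\|\big)\dx t<\infty .
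\end{equation}
Indeed, it is classical that $Au$ is bounded in $H$ and that $u'=\partial_tu$ belongs to $L^2(0,T;V)$. Hence $\partial_tu'+Au'=-P(u'\cdot\nabla u+u\cdot\nabla u')$ lies in $L^2(0,T;H)$, and this source contributes to $Au'$ a term in $L^2(0,T;H)$. Moreover $u'(0)\in H\cap H^1(\Omega)$, and this space is contained in $D(A^{1/8})$ by \cite{FM}. So $\|Ae^{-tA}u'(0)\|\leq Kt^{-7/8}$, which is integrable.

\section{Statement and proof of the results}\label{sect:results}

Set $\theta=1/(4C_\Omega)$ and $L=|\log h|$. An event is called \emph{negligible} if, for every $k$, its probability is $O(h^k)$ as $h\to0$, uniformly over the values of $N$ and $\eps$ allowed in the statement.

\begin{theo}\label{theo:reg}
Let $u_0$ be regular. Assume that $\eps\leq\theta\sqrt h$ and $N\eps^2\geq L^6$. There is a constant $K$ such that, outside a negligible event,
$$\max_{n\leq T/h}\|w^n-u(nh)\|\leq K\sqrt h,$$
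and the system contains at most $KN$ particles up to time $T$.
\end{theo}

The choice $h=\theta^{-2}(\log N)^6/N$, $\eps=\theta\sqrt h$ gives an error $O(N^{-1/2}(\log N)^3)$. Up to the logarithm, this is the size of the initial sampling error. The next theorem covers initial vortex sheets, and impulsive starts, for which $u_0$ slips along the wall.

\begin{theo}\label{theo:rough}
Let $u_0\in H$ be such that $\curl u_0$ is a finite measure. Assume that $\eps\leq\theta\sqrt h$ and $N\eps^2\geq h^{-1/2}L^6$. Then, for every $\delta>0$, the event
$$\Big\{\max_{n\leq T/h}\|w^n-u(nh)\|>\delta\Big\}$$
is negligible, where $u$ is the Leray solution.
\end{theo}

\begin{theo}\label{theo:nokill}
For the scheme without killing, the conclusions of Theorems \ref{theo:reg} and \ref{theo:rough} hold for the same initial data as soon as $N\geq h^{-4}$, with the bound $KN$ on the population replaced by $KN/h$.
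\end{theo}

We do not claim that the exponent $4$ is sharp. All constants depend on the viscosity. The linear potential problem \eqref{eq:Pi} is assumed to be solved exactly, and the variant in which particles are reflected by the wall is not treated.

To prove the theorems we rewrite the scheme in terms of velocities. On $\HH$, define
$$Q=e^{h\Delta/2},\qquad S=QPQ,\qquad B=\frac{I-S}h,\qquad\|\varphi\|_h^2=\scal{B\varphi}\varphi ,$$
where $\Delta$ is the Laplacian of the whole plane. The operator $S$ is self-adjoint and $0\leq S\leq I$. For $\varphi\in\HH$, let $\psi_\varphi\in\mathcal L$ be the stream function defined by $\nabla^\perp\psi_\varphi=PQ\varphi$. In $\Omega$, the difference $Q\varphi-PQ\varphi$ is the gradient of a function smooth up to the boundary, so its integral against $v[\mu]$ vanishes. Therefore
\begin{equation}\label{eq:dual}
\scal{Qv[\mu]}\varphi=\int v[\mu]\cdot\nabla^\perp\psi_\varphi=\scal\mu{\psi_\varphi}.
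\end{equation}
Set $r^n=Qv[\omega^n]\in\HH$, so that $w^n=Qr^n$. For $r\in\HH$ and $w=Qr$, define $\Phi(r)\in\HH$ by
$$\scal{\Phi(r)}\varphi=\int\curl w(x)\,\psi_\varphi\big(x+hw(x)\big)\dx x .$$
By \eqref{eq:step} and \eqref{eq:dual},
\begin{equation}\label{eq:rec}
r^0=Qu_0+m^0,\qquad r^{n+1}=\Phi(r^n)+m^{n+1},
\end{equation}
where $m^{n+1}=Qv[\nu_n]$, and $m^0$ is the image by $Qv[\cdot]$ of the initial sampling error. The accumulated noise and the size of the system are measured by
$$z^n=\sum_{k=0}^nS^{n-k}m^k,\qquad M_n=\frac{\text{number of particles at time }nh}N+\sum_{j=1}^J|\Gamma^n_j|.$$
Note that $|\omega^n|\leq C_\Omega M_n$. After creation there are at most $2C_\Omega NM_n+1$ particles.

The first proposition is deterministic. It says that the scheme is accurate as long as the noise is small.

\begin{prop}\label{prop:stab}
There is $c>0$ with the following property. Let $\bar u$ be a regular solution such that $\eta=\|u_0-\bar u(0)\|\leq c$. If $h$ is small enough, $n\leq T/h$, and $\|z^k\|\leq\sqrt h$ for all $k\leq n$, then
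\begin{gather*}
\|w^n-\bar u(nh)\|\leq C\eta+K\sqrt h,\qquad\|\nabla w^n\|\leq K+C\eta h^{-1/2},\\
\sqrt h\|w^n\|_\infty+h\|\nabla w^n\|_\infty\leq1/2.
\end{gather*}
\end{prop}

The second one bounds the noise and the population together. Let $\beta=1$ when we are proving the statements for regular data, and $\beta=h^{-1/2}$ otherwise. Let $\Lambda=K_0\beta$ for the scheme with killing, and $\Lambda=K_0\beta/h$ for the scheme without killing.

\begin{prop}\label{prop:noise}
Under the assumptions of any of the three theorems, one can choose $K_0\geq1$ so that, outside a negligible event, $\|z^n\|\leq\sqrt h$ and $M_n\leq\Lambda$ for all $n\leq T/h$.
\end{prop}

These propositions are proved in Sections \ref{sect:stab} and \ref{sect:noise}. The theorems follow from them directly.

\begin{proof}[Proof of Theorems \ref{theo:reg}, \ref{theo:rough} and \ref{theo:nokill}]
We work outside the negligible event of Proposition \ref{prop:noise}, which gives the bounds on the population. If $u_0$ is regular, apply Proposition \ref{prop:stab} with $\bar u=u$ and $\eta=0$. In general, Proposition \ref{prop:stab} and \eqref{eq:leray} bound the error by $C\eta+K\sqrt h$, where $C$ does not depend on $\bar u$. Choose $\bar u$ with $\eta\leq c$ and $C\eta\leq\delta/2$, and let $h\to0$.
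\end{proof}

\subsection{Proof of Proposition \ref{prop:stab}}\label{sect:stab}

We use three lemmas, proved in Section \ref{sect:lemmas}. From now on $L\geq2$. The first lemma shows that $\|\cdot\|_h$ plays the role of the norm of $V$. In particular $B$ is invertible.

\begin{lem}\label{lem:norm}
For $\varphi\in\HH$, one has $\|\varphi\|_h\leq h^{-1/2}\|\varphi\|$ and
\begin{gather}
\|\varphi\|+\|\nabla Q\varphi\|+h^{-1/2}\big(\|\varphi-Q\varphi\|+\|(I-P)Q\varphi\|\big)\leq C\|\varphi\|_h,\label{eq:norm}\\
\|\nabla\psi_\varphi\|_\infty\leq C\sqrt L\,\|\varphi\|_h,\qquad\|\psi_\varphi\|_\infty\leq C\sqrt L\,\|\varphi\|.\label{eq:sup}
\end{gather}
\end{lem}

The second one explains why the no-slip condition appears in the limit.

\begin{lem}\label{lem:ell}
For $f\in\HH$,
$$\|B^{-1}f-A^{-1}Pf\|_h\leq Ch^{1/4}\|f\|,\qquad\|B^{-1}f-A^{-1}Pf\|\leq C\sqrt h\,\|f\|.$$
\end{lem}

The third one handles convection. We write $\|F\|_*=\sup\{\scal F\varphi:\|\varphi\|_h\leq1\}$.

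\begin{lem}\label{lem:conv}
Let $\bar u$ be the value of a regular solution at some time in $[0,T]$. Let $r=\bar u+y+q$ in $\HH$, with $\|q\|\leq K\sqrt h$ and $\|q\|_h\leq2$. There is $c_0>0$, depending only on $\Omega$, such that if $\|y\|\leq c_0$ and $h$ is small enough, then $w=Qr$ satisfies $\sqrt h\|w\|_\infty+h\|\nabla w\|_\infty\leq1/2$, and
$$\Phi(r)=Sr-hP(\bar u\cdot\nabla\bar u)+hF,$$
where
$$\|F\|_*\leq\big(K\sqrt h+C\|y\|\big)\big(1+\|\nabla\bar u\|+\|y\|_h\big)+C\|\bar u\|_4\|y\|^{1/2}\|y\|_h^{1/2}.$$
\end{lem}

Write $\bar u^k=\bar u(kh)$ and $U^k=B^{-1}A\bar u^k$. We decompose $r^k=\bar u^k+y^k+q^k$, with
$$y^k=r^k-U^k-z^k,\qquad q^k=z^k+U^k-\bar u^k .$$
By Lemma \ref{lem:ell} and the assumption on $z^k$, for $h$ small and $k\leq n$ we have $\|q^k\|\leq K\sqrt h$ and $\|q^k\|_h\leq1+Kh^{1/4}\leq2$. Also $y^0=Qu_0-U^0$, so that $\|y^0\|\leq\eta+K\sqrt h$.

Suppose that $k<n$ and $\|y^k\|\leq c_0$. We have $SU^k=U^k-hA\bar u^k$. Hence \eqref{eq:rec}, Lemma \ref{lem:conv} and the equation for $\bar u$ give
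$$y^{k+1}=Sy^k+hF^k+f^k,\qquad f^k=U^k-U^{k+1}+h\partial_t\bar u(kh).$$
The last term equals
$$f^k=-\int_{kh}^{(k+1)h}\Big((B^{-1}A-I)\partial_t\bar u(t)+\partial_t\bar u(t)-\partial_t\bar u(kh)\Big)\dx t ,$$
so that $\sum_k\|f^k\|\leq K\sqrt h$ by Lemma \ref{lem:ell} and \eqref{eq:reg}.

Since $0\leq S\leq I$, we have $\|Sy\|^2\leq\|y\|^2-h\|y\|_h^2$ and $\|Sy\|_h\leq\|y\|_h$. Moreover $h\|F\|^2\leq\|F\|_*^2$. Therefore
\begin{align*}
\|Sy+hF\|^2&\leq\|y\|^2-h\|y\|_h^2+2h\|F\|_*\|y\|_h+h\|F\|_*^2\\
&\leq\|y\|^2-\frac h2\|y\|_h^2+3h\|F\|_*^2 .
\end{align*}
Ladyzhenskaya's inequality $\|f\|_4^2\leq C\|f\|\|\nabla f\|$ gives $\|\bar u^k\|_4^4\leq C\|\nabla\bar u^k\|^2$. After decreasing $c_0$ if needed, Lemma \ref{lem:conv} and Young's inequality then yield, for $h$ small,
$$3\|F^k\|_*^2\leq\frac12\|y^k\|_h^2+\alpha_k\big(\|y^k\|^2+Kh\big),\qquad\alpha_k=C\big(1+\|\nabla\bar u^k\|^2\big).$$
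With this value of $K$, set $E_k=(\|y^k\|^2+Kh)^{1/2}$. We have obtained
$$E_{k+1}\leq(1+h\alpha_k)E_k+\|f^k\| .$$
By the energy equality and the convergence of Riemann sums, $h\sum_{k\leq T/h}\alpha_k\leq C$ for $h$ small. So $E_{k+1}\leq C\eta+K\sqrt h$ as long as $\|y^0\|,\dots,\|y^k\|\leq c_0$. This bound is itself smaller than $c_0$ when $c$ and $h$ are small, so by induction it holds up to the index $n$.

Finally $w^n=Q\bar u^n+Qy^n+Qq^n$ and $\|Q\bar u^n-\bar u^n\|\leq C\sqrt h\|\nabla\bar u^n\|$. The three estimates of the proposition follow from Lemmas \ref{lem:norm} and \ref{lem:conv}.\qed

\subsection{Proof of Proposition \ref{prop:noise}}\label{sect:noise}

Let $\tau$ be the first index $n$ such that $\|z^n\|>\sqrt h$ or $M_n>\Lambda$. It is a stopping time. All time indices below are at most $T/h$. We apply Proposition \ref{prop:stab} with $\bar u=u$ if $\beta=1$, and with one fixed admissible $\bar u$ otherwise. For $n<\tau$ we get
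\begin{equation}\label{eq:apriori}
\sqrt h\|w^n\|_\infty+h\|\nabla w^n\|_\infty\leq\frac12,\qquad|\omega^n\kappa_n|\leq\|\curl w^n\|_1\leq K_1\beta .
\end{equation}
For the last bound, the integral of $|\curl w^n|$ over the points within distance $1$ of $\Omega$ is at most $C\|\nabla w^n\|$. The rest of the integral is at most $C_\Omega\Lambda e^{-1/4h}$, which is less than $1$ for $h$ small. In this section $K_1$ and $K_2$ do not depend on $K_0$, whereas $K$ and the required smallness of $h$ may.

We use Burkholder's inequality \cite{burkholder}, in the following form. For martingale differences $d_l$ with values in a Hilbert space and $p\geq2$,
\begin{equation}\label{eq:burk}
\Big(\E\Big\|\sum_ld_l\Big\|^p\Big)^{1/p}\leq p\Big(\sum_l\big(\E\|d_l\|^p\big)^{2/p}\Big)^{1/2}.
\end{equation}
We always take $p=L$. By Markov's inequality, a random variable whose $L^p$ norm is at most $KL^{-1/2}a$ exceeds $a$ with probability at most $(KL^{-1/2})^L$, which is negligible. A union of $O(1/h)$ such events is still negligible.

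During step $n$, reveal the creation trials one at a time, and then the moves of the single particles and of the couples one at a time. This writes
\begin{equation}\label{eq:mart}
\nu_n=\frac1N\sum_l\big(\xi_l-\E[\xi_l\mid\text{past}]\big).
\end{equation}
For a trial, $\xi_l$ is $0$ or $\pm(\kappa_n(x,\cdot)-\delta_x)$, where $x$ is the position created. For a move, $\xi_l$ is the sum of $\gamma_i(\delta_{X_i'}-\delta_{X_i})$ over the one or two particles involved. On $\{n<\tau\}$ there are at most $K\Lambda N$ terms, and we pad the sum with zeros to make their number deterministic. On this event, \eqref{eq:apriori} and the Gaussian law of each $Y_i$ give
\begin{equation}\label{eq:xi}
|\xi_l|\leq4,\qquad|\scal{\xi_l}\psi|\leq D_l\|\nabla\psi\|_\infty\ \text{ for }\psi\in\mathcal L,
\end{equation}
where $D_l\one_{n<\tau}$ has $L^p$ norm at most $C\sqrt{ph}$.

\medskip\noindent\emph{1. The noise.}
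Let $\hat z^n$ be defined as $z^n$, with $m^{k+1}$ replaced by $m^{k+1}\one_{k<\tau}$. Then $\hat z^n=z^n$ for $n\leq\tau$. By the spectral theorem,
$$\|S^j\varphi\|_h^2\leq\frac{\|\varphi\|^2}h\sup_{\lambda\in[0,1]}(1-\lambda)\lambda^{2j}\leq\frac{\|\varphi\|^2}{h(j+1)} .$$
Let $d\in\HH$ be the contribution to $m^{k+1}\one_{k<\tau}$ of one term of \eqref{eq:mart}. We have $\scal{S^jd}\varphi=\scal d{S^j\varphi}$. So \eqref{eq:dual}, \eqref{eq:xi} and \eqref{eq:sup} show that $\|S^jd\|$ has $L^p$ norm at most
$$\frac CN\sqrt{ph}\,\sqrt{\frac L{h(j+1)}}=\frac{CL}{N\sqrt{j+1}} .$$
Likewise $m^0$ is a sum of at most $KN$ independent centered terms, each of norm at most $C\sqrt L/N$ by the second estimate in \eqref{eq:sup}. For fixed $n$, \eqref{eq:burk} gives
$$\big(\E\|\hat z^n\|^p\big)^{1/p}\leq KL\Big(\frac{\Lambda L^2}N\sum_{j\leq T/h}\frac1{j+1}\Big)^{1/2}\leq KL^{5/2}\sqrt{\frac\Lambda N}.$$
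In all the cases considered, $\Lambda/N\leq KhL^{-6}$. Hence, outside a negligible event, $\|z^n\|\leq\sqrt h$ for all $n\leq\tau$.

It remains to show that, outside a negligible event, $M_n\leq\Lambda$ for all $n\leq\tau$. The two facts together rule out $\tau\leq T/h$. Note that $M_0\leq|\curl u_0|+1\leq\Lambda$ for $K_0$ large.

\medskip\noindent\emph{2. The population, with killing.}
For a measure $\mu$ on $\overline\Omega$, set
$$[\mu]=\sum_{\mathsf c}|\mu(\mathsf c)|+\sum_{j=1}^J|\mu(O_j)|\leq2|\mu| .$$
This is the $\ell^1$ norm of a vector with at most $C\eps^{-2}$ coordinates. It is therefore at most $C/\eps$ times the Euclidean norm of that vector, which is itself at most $2|\mu|$. Apply \eqref{eq:burk} in this Euclidean space. On $\{n<\tau\}$, both $\Pi\nu_n$ and $\tilde s^n-s^n$ are sums of at most $K\Lambda N$ martingale differences of total variation at most $C/N$. So $[\Pi\nu_n]\one_{n<\tau}$ and $[\tilde s^n-s^n]\one_{n<\tau}$ have $L^p$ norms at most
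$$\frac{KL}\eps\sqrt{\frac\Lambda N}\leq KL^{-2}.$$
Outside a negligible event, they are at most $1$ for all $n$. Then \eqref{eq:step}, \eqref{eq:apriori} and the bound on $M_0$ give
$$[\omega^n]\leq K_2\beta\quad\text{for }n\leq\tau,\qquad[\tilde\omega^n]\leq K_2\beta+1\quad\text{for }n<\tau .$$

Let $n<\tau$. There are at most $N[\tilde\omega^n]$ single particles. The couples survive independently, each with probability at most $\theta$. By \eqref{eq:burk} again, outside a negligible event the number of surviving paired particles is at most
$$\theta(2C_\Omega N\Lambda+1)+N\leq N(\Lambda/2+2).$$
Finally $\sum_j|\Gamma_j^{n+1}|\leq[\omega^{n+1}]$. Adding the three contributions,
$$M_{n+1}\leq2K_2\beta+3+\Lambda/2 .$$
This is at most $\Lambda$ if $K_0\geq4K_2+6$.

\medskip\noindent\emph{3. The population, without killing.}
Now we only have
\begin{equation}\label{eq:cumul}
M_{n+1}\leq M_0+\sum_{k\leq n}\big(|s^k|+1\big)+|s^{n+1}| ,
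\end{equation}
with $|s^0|\leq C_\Omega M_0$ and $s^{n+1}=s[\omega^n\kappa_n]+s[\nu_n]$. Let $n<\tau$, and let $W$ be the set of points of $\Omega$ at distance less than $\ell=h^2/L$ from the wall. We split $\nu_n$ into its parts outside and inside $W$.

The kernel $\mathfrak p(x,\cdot)$ is a probability density bounded by $C/\mathrm{dist}(x,\partial\Omega)$. So the density of $s[\one_{W^c}\mu]$ has norm at most $C\ell^{-1/2}|\mu|$ in $L^2(\partial\Omega)$. By \eqref{eq:burk} in this space, $|s[\one_{W^c}\nu_n]|\one_{n<\tau}$ has $L^p$ norm at most
$$KL\sqrt{\frac\Lambda{N\ell}}\leq KL^{3/2}h^{1/4}.$$
By \eqref{eq:apriori}, the map $x\mapsto x+hw^n(x)$ is a diffeomorphism with Jacobian at least $1/4$. Hence $\kappa_n(x,W)\leq C\ell/h$ for all $x$, and \eqref{eq:step} gives
$$|\one_W\nu_n|\leq\frac1N\#\{i:X_i'\in W\}+\frac{K\Lambda\ell}h .$$
The last term is at most $K\beta/L$, and so is the conditional mean of the first one. The fluctuation of the first term has $L^p$ norm at most $KL\sqrt{\Lambda/N}$ on $\{n<\tau\}$.

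Thus, outside a negligible event, $|s[\nu_n]|\leq\beta$ for all $n<\tau$. With \eqref{eq:apriori}, this gives $|s^n|\leq K_2\beta$ for all $n\leq\tau$. By \eqref{eq:cumul}, $M_n\leq\Lambda=K_0\beta/h$ for all $n\leq\tau$ if $K_0$ is large enough.\qed

\subsection{Proofs of Lemmas \ref{lem:norm} to \ref{lem:conv}}\label{sect:lemmas}

\begin{proof}[Proof of Lemma \ref{lem:norm}]
The first bound holds because $S\geq0$. With the unitary Fourier transform,
\begin{equation}\label{eq:form}
\|\varphi\|_h^2=\int\frac{1-e^{-h|\zeta|^2}}h|\hat\varphi(\zeta)|^2\dx\zeta+\frac1h\|(I-P)Q\varphi\|^2 .
\end{equation}
The multiplier is comparable to $|\zeta|^2\wedge h^{-1}$. This bounds the last three terms in \eqref{eq:norm}, and also gives $\|\nabla^2Q\varphi\|\leq Ch^{-1/2}\|\varphi\|_h$. Since $\Omega$ is bounded, a cutoff and Poincar\'e's inequality give
$$\|Q\varphi\|\leq C\|\nabla Q\varphi\|+C\|Q\varphi\|_{L^2(\Omega^c)}.$$
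Outside $\Omega$ we have $Q\varphi=(I-P)Q\varphi$. This completes the proof of \eqref{eq:norm}.

The Brezis--Gallou\"et inequality \cite{BrG} implies that $\|f\|_{L^\infty(\Omega)}\leq Ca\sqrt L$ whenever $\|f\|_{H^1(\Omega)}\leq a$ and $\|f\|_{H^2(\Omega)}\leq ah^{-1/2}$. As $P$ is bounded on $H^1(\Omega)$ and $H^2(\Omega)$, we may apply it to $f=PQ\varphi$ with $a=C\|\varphi\|_h$, and to $f=\psi_\varphi$ with $a=C\|\varphi\|$. This proves \eqref{eq:sup}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ell}]
Write $v_f=A^{-1}Pf$ and $U_f=B^{-1}f$, and let $p_f$ be the pressure associated with $v_f$.

If $F\in H^1(\Omega)$ is extended by zero, then $\|F(\cdot+x)-F\|^2\leq C|x|\|F\|^2_{H^1(\Omega)}$. To see this for $|x|\leq1$, write $F=\one_\Omega\tilde F$ with $\tilde F\in H^1(\R^2)$, and use the trace inequality on the curves parallel to the wall within distance $|x|$. We apply this to $F=\nabla v_f$ and integrate against $g(x)\dx x$. The result is
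\begin{equation}\label{eq:besov}
\int|\zeta|^2\big(1\wedge h|\zeta|^2\big)|\hat v_f(\zeta)|^2\dx\zeta\leq C\sqrt h\,\|f\|^2 .
\end{equation}
Since $Pv_f=v_f$, it follows that
\begin{equation}\label{eq:leak}
\|(I-P)Qv_f\|\leq\|Qv_f-v_f\|\leq Ch^{3/4}\|f\| .
\end{equation}

Let $R=h^{-1}\int_0^he^{t\Delta}\dx t$, so that $(I-Q^2)/h=-\Delta R$. For $\varphi\in\HH$,
\begin{equation}\label{eq:B}
\scal{Bv_f}\varphi=\scal{\nabla v_f}{\nabla R\varphi}+\frac1h\scal{(I-P)Qv_f}{(I-P)Q\varphi}.
\end{equation}
By \eqref{eq:leak} and \eqref{eq:norm}, the last term is at most $Ch^{1/4}\|f\|\|\varphi\|_h$ in absolute value. Since $R\varphi$ is divergence free, Green's formula gives
$$\scal{\nabla v_f}{\nabla R\varphi}-\scal f\varphi=\scal{Pf}{R\varphi-\varphi}-\scal f{(I-P)\varphi}+\int_{\partial\Omega}(\partial_nv_f-p_fn)\cdot R\varphi\,\dx S .$$
From \eqref{eq:form} and \eqref{eq:norm},
$$\|R\varphi\|_{H^1(\R^2)}\leq C\|\varphi\|_h,\qquad\|R\varphi-\varphi\|+\|(I-P)\varphi\|\leq C\sqrt h\,\|\varphi\|_h .$$
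In particular $\|R\varphi\|_{L^2(\Omega^c)}\leq C\sqrt h\|\varphi\|_h$. We estimate the trace of $R\varphi$ from the side of the solid:
$$\|R\varphi\|^2_{L^2(\partial\Omega)}\leq C\|R\varphi\|_{L^2(\Omega^c)}\|R\varphi\|_{H^1(\R^2)}\leq C\sqrt h\,\|\varphi\|_h^2 .$$
Altogether $|\scal{Bv_f-f}\varphi|\leq Ch^{1/4}\|f\|\|\varphi\|_h$. Taking $\varphi=v_f-U_f$ proves the first estimate.

For the second one, let $f'\in\HH$. Then
$$\scal{U_f-v_f}{f'}=\scal{B(U_f-v_f)}{U_{f'}-v_{f'}}+\scal{f-Bv_f}{v_{f'}} .$$
The first term is at most $C\sqrt h\|f\|\|f'\|$ by the first estimate. Since $\scal f{v_{f'}}=\scal{\nabla v_f}{\nabla v_{f'}}$, formula \eqref{eq:B} shows that the second term equals
$$\scal{\nabla v_f}{\nabla(I-R)v_{f'}}-\frac1h\scal{(I-P)Qv_f}{(I-P)Qv_{f'}} .$$
The multiplier of $I-R$ lies between $0$ and $1\wedge h|\zeta|^2$. So \eqref{eq:besov} and \eqref{eq:leak} bound this expression by $C\sqrt h\|f\|\|f'\|$.
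\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:conv}]
Set $a=K\sqrt h+C\|y\|$ and $b=1+\|\nabla\bar u\|+\|y\|_h$. We have $\|\bar u\|_\infty\leq K$ by \eqref{eq:reg}. The heat kernel satisfies $\sqrt h\|Qf\|_\infty+h\|\nabla Qf\|_\infty\leq C\|f\|$ and $\sqrt h\|\nabla Qf\|_\infty\leq C\|f\|_\infty$. Together with \eqref{eq:norm}, this gives
$$\sqrt h\|w\|_\infty+h\|\nabla w\|_\infty+\|w-\bar u\|\leq a,\qquad\|\nabla w\|\leq Cb .$$
We choose $c_0$ and $h$ so that $a\leq1/2$. The maps $\Theta_\lambda(x)=x+\lambda hw(x)$, $\lambda\in[0,1]$, are then diffeomorphisms with Jacobian at least $1/4$.

Let $\|\varphi\|_h\leq1$ and $\psi=\psi_\varphi$. Since $\curl(w\cdot\nabla w)=w\cdot\nabla\curl w$, integration by parts gives
$$\int\psi\curl w=\scal{Sr}\varphi,\qquad\int(w\cdot\nabla\psi)\curl w=-\scal{w\cdot\nabla w}{PQ\varphi}.$$
Therefore
$$\frac1h\scal{\Phi(r)-Sr}\varphi=-\scal{w\cdot\nabla w}{PQ\varphi}+\int_0^1\!\!\int w\cdot\big(\nabla\psi\circ\Theta_\lambda-\nabla\psi\big)\curl w\,\dx x\,\dx\lambda .$$
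Up to a rotation, $\nabla\psi$ is $Q\varphi-(I-P)Q\varphi$. Hence
$$\|\nabla\psi\circ\Theta_\lambda-\nabla\psi\|\leq Ch\|w\|_\infty\|\nabla Q\varphi\|+C\|(I-P)Q\varphi\|\leq C\sqrt h ,$$
and the double integral is at most $C\sqrt h\|w\|_\infty\|\nabla w\|\leq Cab$.

Next,
\begin{align*}
\scal{w\cdot\nabla w}{PQ\varphi}-\scal{P(\bar u\cdot\nabla\bar u)}\varphi={}&-\scal{w\otimes w-\bar u\otimes\bar u}{\nabla Q\varphi}\\
&-\scal{w\cdot\nabla w-\bar u\cdot\nabla\bar u}{(I-P)Q\varphi}\\
&+\scal{P(\bar u\cdot\nabla\bar u)}{Q\varphi-\varphi}.
\end{align*}
By \eqref{eq:norm}, the last two terms are at most $C\sqrt h\|w\|_\infty\|\nabla w\|+K\sqrt h\leq Cab$ in absolute value. For the first one, we use $\|w-\bar u-Qy\|\leq K\sqrt h$ and Ladyzhenskaya's inequality:
\begin{align*}
\|w\otimes w-\bar u\otimes\bar u\|&\leq\|w-\bar u\|_4^2+2\|\bar u\|_4\|Qy\|_4+2\|\bar u\|_\infty\|w-\bar u-Qy\|\\
&\leq Cab+C\|\bar u\|_4\|y\|^{1/2}\|y\|_h^{1/2}+K\sqrt h .
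\end{align*}
Summing these bounds gives the estimate on $\|F\|_*$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BG} J.~T. Beale and C.~Greengard. Convergence of Euler--Stokes splitting of the Navier--Stokes equations. \emph{Comm. Pure Appl. Math.} 47 (1994), 1083--1115.
\bibitem{BP} G.~Benfatto and M.~Pulvirenti. Convergence of Chorin--Marsden product formula in the half-plane. \emph{Comm. Math. Phys.} 106 (1986), 427--458.
\bibitem{BrG} H.~Brezis and T.~Gallou\"et. Nonlinear Schr\"odinger evolution equations. \emph{Nonlinear Anal.} 4 (1980), 677--681.
\bibitem{burkholder} D.~L. Burkholder. Sharp inequalities for martingales and stochastic integrals. \emph{Ast\'erisque} 157--158 (1988), 75--94.
\bibitem{chorin} A.~J. Chorin. Numerical study of slightly viscous flow. \emph{J. Fluid Mech.} 57 (1973), 785--796.
\bibitem{CHMM} A.~J. Chorin, T.~J.~R. Hughes, M.~F. McCracken and J.~E. Marsden. Product formulas and numerical algorithms. \emph{Comm. Pure Appl. Math.} 31 (1978), 205--256.
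\bibitem{FHM} N.~Fournier, M.~Hauray and S.~Mischler. Propagation of chaos for the 2D viscous vortex model. \emph{J. Eur. Math. Soc.} 16 (2014), 1423--1466.
\bibitem{FM} H.~Fujita and H.~Morimoto. On fractional powers of the Stokes operator. \emph{Proc. Japan Acad.} 46 (1970), 1141--1143.
\bibitem{goodman} J.~Goodman. Convergence of the random vortex method. \emph{Comm. Pure Appl. Math.} 40 (1987), 189--220.
\bibitem{GLM} F.~Grotto, E.~Luongo and M.~Maurelli. Uniform approximation of 2D Navier--Stokes equations with vorticity creation by stochastic interacting particle systems. \emph{Nonlinearity} 36 (2023).
\bibitem{hald} O.~H. Hald. Convergence of a random method with creation of vorticity. \emph{SIAM J. Sci. Statist. Comput.} 7 (1986), 1373--1386.
\bibitem{JW} P.-E. Jabin and Z.~Wang. Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels. \emph{Invent. Math.} 214 (2018), 523--591.
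\bibitem{jourdain} B.~Jourdain. Probabilistic characteristics method for a one-dimensional inviscid scalar conservation law. \emph{Ann. Appl. Probab.} 12 (2002), 334--360.
\bibitem{JM} B.~Jourdain and S.~M\'el\'eard. Probabilistic interpretation and particle method for vortex equations with Neumann's boundary condition. \emph{Proc. Edinb. Math. Soc.} 47 (2004), 597--624.
\bibitem{JR} B.~Jourdain and R.~Roux. Convergence of a stochastic particle approximation for fractional scalar conservation laws. arXiv:1006.4047 (2010).
\bibitem{kato} T.~Kato. Trotter's product formula for an arbitrary pair of self-adjoint contraction semigroups. In \emph{Topics in Functional Analysis}, Academic Press, 1978, 185--195.
\bibitem{LR} T.~Lindvall and L.~C.~G. Rogers. Coupling of multidimensional diffusions by reflection. \emph{Ann. Probab.} 14 (1986), 860--872.
\bibitem{LZK} Z.~Liu, S.~Zhang and M.~H. Kalos. Model fermion Monte Carlo method with antithetical pairs. \emph{Phys. Rev. E} 50 (1994), 3220--3229.
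\bibitem{long} D.-G. Long. Convergence of the random vortex method in two dimensions. \emph{J. Amer. Math. Soc.} 1 (1988), 779--804.
\bibitem{MP} C.~Marchioro and M.~Pulvirenti. Hydrodynamics in two dimensions and vortex theory. \emph{Comm. Math. Phys.} 84 (1982), 483--503.
\bibitem{temam} R.~Temam. \emph{Navier--Stokes Equations: Theory and Numerical Analysis}. North-Holland, 1977.
\bibitem{thomee} V.~Thom\'ee. \emph{Galerkin Finite Element Methods for Parabolic Problems}. Second edition, Springer, 2006.
\end{thebibliography}

\end{document}
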